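# Quantization of symplectic groupoids to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Karasev, Weinstein and Zakrzewski proposed to quantize a Poisson manifold by quantizing the multiplication of its symplectic groupoid. We prove that this can be done, with associativity modulo $O(\hbar^\infty)$. On an arbitrary Poisson manifold, every star product is equivalent to the expansion of an essentially unique associative Fourier integral operator on the local symplectic groupoid. Globally, a Hausdorff source-simply-connected symplectic groupoid can be quantized as an algebra as soon as it satisfies the Karasev–Maslov quantization condition as a symplectic manifold. The resulting algebra extends Kontsevich's star product.

## 1. Introduction

The graph of the multiplication of a symplectic groupoid $G\rightrightarrows M$ is a canonical relation. The program of [Ka, We, Za] asks for an associative operator quantizing this relation, and hence quantizing the Poisson manifold $M$. Cattaneo, Dherin and Weinstein [CDW4] built an operator calculus for the local version of this problem. They reduced it to the existence of an *associative enhancement*, meaning an amplitude that makes the operator associative, and left existence open.

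The general results known so far concern the first orders in $\hbar$, or Taylor series along the units.

- Karasev and Maslov [KM1, KM2] developed the leading semiclassical approximations. Weinstein and Xu [WX] constructed multiplicative prequantizations.
- Kontsevich [Ko] constructed and classified formal star products. These were related to formal symplectic groupoids in [CDF, Kb], and Cabrera [Ca] constructed the smooth phase function.
- Cabrera and Ledesma [CL] proved that every symplectic groupoid has an associative half-density. This is the leading term of the amplitude.
- Cabrera and Fernandes have announced that non-formal quantization may require partially defined algebras [CF].

To my knowledge, all-order results were known only for special classes, such as linear Poisson structures, certain symmetric spaces, and examples with suitable polarizations [Ha].

### Conventions

Manifolds, including groupoids, are Hausdorff, and $M$ is connected of dimension $m$. The product $gh$ is defined when $s(g)=t(h)$, and $t$ is a Poisson map. On $T^*M$ we use $\{a,b\}=\partial_pa\cdot\partial_xb-\partial_xa\cdot\partial_pb$. Basic facts on symplectic groupoids are in [CFM].

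Put $\nu=\hbar/i$. Star products are bidifferential, have unit $1$, and satisfy $f\star g-g\star f=\nu\{f,g\}+O(\nu^2)$. An *equivalence* is a series of differential operators $T=1+O(\nu)$ with $T1=1$. We write $f\star_Tg=T(T^{-1}f\star T^{-1}g)$.

### Results

A **quantum multiplication** on $G$ is an elliptic bilinear semiclassical Fourier integral operator $\mu$, with classical amplitude, associated with the graph of multiplication, such that microlocally
$$\mu(\mu(u,v),w)=\mu(u,\mu(v,w)),\qquad \mu(1,u)=\mu(u,1)=u\qquad\text{mod } O(\hbar^\infty).$$
Section 4 gives the precise definition. Near its units, $G$ is a neighborhood of the zero section of $T^*M$, and in coordinates
$$\mu(u,v)(x)=\frac1{(2\pi\hbar)^{2m}}\int e^{\frac i\hbar(S(p_1,p_2,x)-p_1y_1-p_2y_2)}a(p_1,p_2,x,\hbar)\,u(y_1)v(y_2)\,dp\,dy .$$
On $\hbar$-independent functions, $\mu$ has an asymptotic expansion $\hat\mu$, which is a star product. This expansion sees only the Taylor series of $a$ at $p=0$. Associativity of $\mu$ is a stronger condition, since $u,v,w$ may oscillate.

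**Theorem A.** *Let $\star$ be any star product on any Poisson manifold $M$, and let $G$ be a local symplectic groupoid integrating $M$. On a neighborhood of the units there is a quantum multiplication whose expansion is equivalent to $\star$. The neighborhood depends neither on $\star$ nor on the order in $\hbar$.*

By [Ko] and [CDW3], it follows that every monoid in the microsymplectic category has an associative enhancement. This solves the problem of [CDW4].

For the global statement, let $H\subset(0,1]$ be a set of values of $\hbar$ accumulating at $0$. Let $\mathcal Q(G)$ be the space of compactly microlocalized semiclassical states on $G$, defined in §2.2.

**Theorem B.** *Let $(G,\omega)$ be a symplectic groupoid with connected, simply connected source fibers. Suppose that*
$$\frac1{2\pi\hbar}\int_\Sigma\omega-\frac12\langle c_1(TG),\Sigma\rangle\in\mathbb Z\tag{Q}$$
*for every $\hbar\in H$ and every 2-sphere $\Sigma$ in a source fiber. Then there is a quantum multiplication on all of $G$. It makes $\mathcal Q(G)$ an associative algebra, and its expansion is equivalent to Kontsevich's star product.*

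*If the source fibers are 2-connected, one may take $H=(0,1]$ and replace Kontsevich's product by any star product on $M$.*

Condition (Q) is already necessary for $\mathcal Q(G)$ to exist. So associativity imposes no further obstruction at any order.

**Theorem C.** *In either setting, let $\mu,\mu'$ be quantum multiplications. Every equivalence from $\hat\mu$ to $\hat\mu'$ is the expansion of a unique elliptic pseudodifferential operator $P$ with $P1=1$ and $P\mu(u,v)=\mu'(Pu,Pv)$.*

Thus locally, and globally for 2-connected source fibers, expansion is an equivalence of categories between quantum multiplications and star products. Section 7 quantizes the inversion, and shows that in general Kontsevich's product cannot be replaced by an arbitrary one in Theorem B.

All operator identities are modulo $O(\hbar^\infty)$. We claim neither exact associativity at fixed $\hbar$ nor $C^*$-norm estimates. Kontsevich's theorem is an input.

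### Method

We correct $\mu$ order by order while comparing $\hat\mu$ with $\star$. An associativity defect of order $\hbar^k$ is a groupoid 3-cocycle. Its van Est image is the Poisson differential of a bivector, which is read off from $\hat\mu-\star$ at order $\hbar^{k+2}$. The only remaining obstructions are periods over spheres in source fibers. They vary continuously, so it suffices to compute them over regular leaves. There we compare with composition of integral kernels and show that they vanish for Kontsevich's product.

## 2. Semiclassical calculus

### 2.1 Standard facts

Let $\mathcal C$ be the sheaf of semiclassical microfunctions on $T^*\mathbb R^n$. Its compactly supported sections are the tempered, compactly microlocalized families $(u_\hbar)_{\hbar\in H}$, modulo $O(\hbar^\infty)$. A *scalar* is a function $\zeta$ on $H$ whose modulus is a positive constant times a power of $\hbar$.

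A *Lagrangian module* along a Lagrangian submanifold $\Lambda$ is a subsheaf $\mathcal S\subset\mathcal C|_\Lambda$ that locally consists of all integrals
$$\zeta(\hbar)\int e^{i\phi(x,\theta)/\hbar}a(x,\theta,\hbar)\,d\theta,\qquad a\sim\sum_{k\ge0}\hbar^ka_k .$$
Here $\zeta$ is a fixed scalar and $\phi$ is a fixed nondegenerate phase function for $\Lambda$. We use the following standard facts [GS].

**(A1)** Locally $\mathcal S\cong C^\infty_\Lambda[[\hbar]]$. A change of phase function acts by a scalar times a series of differential operators, whose leading term is multiplication by a nowhere zero function. Hence Lagrangian modules are locally unique up to scalars, and their germs form a covering space of $\Lambda$.

The principal symbol $\sigma$ identifies $\mathcal S/\hbar\mathcal S$ with the sections of the half-density bundle tensored with a flat line bundle. A section is *elliptic* if its symbol is nowhere zero. Symbols lift to global sections by partitions of unity, and $\hbar$-adic limits exist by Borel's lemma.

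**(A2)** If two canonical relations compose transversally to an embedded relation, then composition of kernels maps two given Lagrangian modules to a Lagrangian module. Composition is defined on germs and is associative. On symbols it is the product, under an isomorphism of the symbol lines.

**(A3)** Call an elliptic operator quantizing a symplectomorphism *flat* if its symbol is the Liouville half-density times a locally constant section. Flat operators are closed under products, inverses and transposes, and preserve the flat structures in (A1). For them, Egorov's theorem for Weyl symbols holds with error $O(\hbar^2)$; see [HS, §2].

### 2.2 Quantized symplectic manifolds

The following is an all-order form of the construction of [KM1]; compare [PS].

Take a good cover of a symplectic manifold $(X,\omega)$ by Darboux charts. Quantize the transition maps, for all $\hbar\in(0,1]$, by flat operators $U_{\alpha\beta}=U_{\beta\alpha}^{-1}$ that are unitary to leading order. Apart from the normalizing power of $\hbar$, we allow here only scalars $\epsilon e^{i\ell/\hbar}$ with constants $\epsilon\in U(1)$ and $\ell\in\mathbb R$. We call this family an *atlas* if
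$$U_{\alpha\beta}U_{\beta\gamma}=w_{\alpha\beta\gamma}U_{\alpha\gamma},\qquad w_{\alpha\beta\gamma}=\epsilon_{\alpha\beta\gamma}\,e^{i\ell_{\alpha\beta\gamma}/\hbar}.\tag{2.1}$$

**Lemma 2.1.** *Atlases exist. Any two are isomorphic, up to scalars, after refining the covers.*

*Proof.* Flatness gives (2.1) to leading order, with $w$ a cocycle. If (2.1) holds modulo $\hbar^k$, the symbols of the errors form a Čech 2-cocycle of smooth functions. This is a coboundary, so corrections $1+O(\hbar^k)$ to the $U_{\alpha\beta}$ remove it. Now pass to the limit.

Given two atlases, transport them to common charts by flat operators and adjust scalars so that they agree to leading order. Their cocycles $w$ then coincide. If the atlases agree modulo $\hbar^k$, their difference is a Čech 1-cocycle of smooth functions. Pseudodifferential operators $1+O(\hbar^k)$ on the charts remove it. ∎

By the computation of Karasev and Maslov [KM1, KM2], $[\ell]=\pm[\omega]$ and $[\epsilon]=\exp(i\pi c_1(TX))$. The second equality comes from lifting the linearized transition maps to the metaplectic group. Thus $w$ is a $U(1)$-coboundary for every $\hbar\in H$ exactly when
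$$[\omega]/2\pi\hbar-c_1(TX)/2\quad\text{has integral periods for all }\hbar\in H.\tag{2.2}$$

In that case, multiply the $U_{\alpha\beta}$ by unimodular scalars so that they form a cocycle, and glue the sheaves $\mathcal C$. We call the result a *quantization* of $X$, and write $\mathcal Q(X)$ for its compactly supported sections. By Lemma 2.1 it is unique up to isomorphism and twisting by an $\hbar$-dependent flat unitary line bundle.

Half-densities on $M$ give the standard quantization of $T^*M$. Quantizations pull back under local symplectomorphisms and have products. The transposed inverse atlas quantizes $\overline X$. Facts (A1) and (A2) hold on quantized manifolds.

## 3. Groupoid cochains

### 3.1 A topological lemma

**Lemma 3.1.** *Let $q:Y\to Z$ be a submersion with a section and with connected, simply connected fibers.*

*(a) Every covering space of $Y$ is pulled back from its restriction to the section.*

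*(b) A smooth family of closed 1-forms on the fibers has a smooth family of primitives. So does a smooth family of closed 2-forms whose integrals over all 2-spheres vanish.*

*(c) Let a closed real 2-form on $Y$ be exact along the section and have integral periods on 2-spheres in the fibers. Then all its periods are integral.*

*Proof.* Paths and discs in a fiber extend to smooth families in nearby fibers. So $Y$ is covered by open sets $Y_i$ with smooth families of fiberwise paths from the section to $y\in Y_i$. Any two such families are locally joined by a smooth family of fiberwise homotopies. Lifting these paths proves (a), and integrating along them proves (b) for 1-forms.

For a 2-form $\Omega$ as in (b), integration along the paths gives primitives $\alpha_i$ of $\Omega$. Integration over the homotopies gives functions with $df_{ij}=\alpha_i-\alpha_j$. Since the periods vanish, the $f_{ij}$ are well defined and form a cocycle. A partition of unity then gives a global primitive.

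In (c), first subtract an exact form pulled back from $Z$, so that $\Omega$ vanishes along the section. The same construction now gives forms $\alpha_i$ on $Y_i$ and a cocycle $f_{ij}$ modulo $\mathbb Z$. These define a circle bundle with curvature $\Omega$. ∎

### 3.2 The nerve

Write a composable string $(g_1,\dots,g_n)$ as $g_j=z_{j-1}z_j^{-1}$. The points $z_0,\dots,z_n$ lie in one source fiber and are determined up to a common right translation. We define open sets $G_n$ of strings, with $G_0=M$, in two cases.

**Global case.** For $G$ as in Theorem B, $G_n$ consists of all composable strings.

**Local case.** Choose a right-invariant Riemannian metric on the source fibers. Let $B_x\subset s^{-1}(x)$ be the open ball of radius $r(x)$ about $1_x$, where $r>0$ is continuous. Take $r$ so small that each $B_x$ is strongly convex, and that composable products of at most ten elements of these balls and their inverses are defined and associative. Let $G_n$ consist of the strings having a representative with all $z_j$ in one ball $B_x$.

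In both cases $G_\bullet$ is stable under deleting, repeating and permuting the $z_j$. Deleting the last point is a submersion $G_{n+1}\to G_n$ with a section. Its fibers are
$$F(z_0,\dots,z_n)=\{y:(z_0,\dots,z_n,y)\in G_{n+1}\}.$$
In the global case these are source fibers. In the local case each is a union of convex balls containing $z_0$, so it contracts to $z_0$ along geodesics. Lemma 3.1 therefore applies in both cases. In particular, $G_n$ is connected and its covering spaces come from $M$.

We never shrink the $G_n$ again. This is what makes the neighborhood in Theorem A independent of the order.

### 3.3 The van Est map

An *$n$-cochain* is a smooth complex function on $G_n$, and
$$\delta c(z_0,\dots,z_{n+1})=\sum_j(-1)^jc(z_0,\dots,\widehat{z_j},\dots,z_{n+1}).$$
All cochains below are *normalized*: they vanish when two consecutive arguments coincide, that is, when some $g_j$ is a unit.

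For a function of $y_0,\dots,y_q$ defined near the diagonal of a manifold, let $\lambda$ differentiate once in each of $y_1,\dots,y_q$, antisymmetrize, and restrict to the diagonal:
$$\lambda(f_0\otimes\cdots\otimes f_q)=f_0\,df_1\wedge\cdots\wedge df_q .$$
Then $\lambda\delta=d\lambda$. For a cochain $c$, the form $\lambda c$ on the source fibers is right-invariant.

The vector fields $\xi_f=\{t^*f,\cdot\}$ are right-invariant, span the tangent spaces of the source fibers, and satisfy $[\xi_f,\xi_g]=\xi_{\{f,g\}}$. Evaluation on them identifies right-invariant forms with multivector fields on $M$. It identifies $d$ with the Chevalley–Eilenberg differential of the Poisson bracket.

Let $c_{z_0\dots z_p}$ be the form on $F(z_0,\dots,z_p)$ obtained by freezing the first $p+1$ arguments of $c$ and applying $\lambda$ to the rest. It vanishes at $z_p$, because $c$ is normalized. From the definition of $\delta$,
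$$(\delta c)_{z_0\dots z_p}=\sum_{j=0}^p(-1)^jc_{z_0\dots\widehat{z_j}\dots z_p}+(-1)^{p+1}d\,c_{z_0\dots z_p},\tag{3.1}$$
where $c$ with an empty subscript means $\lambda c$.

We need the following relative form of the van Est theorem [WX, Cr], with prescribed primitives and no loss of domain.

**Lemma 3.2.**

*(a) If $b$ is a 2-cocycle and $\lambda b=dv$ for a vector field $v$, there is a unique 1-cochain $\kappa$ with $\delta\kappa=b$ and $\lambda\kappa=v$.*

*(b) If $c$ is a 3-cocycle and $\lambda c=d\eta$ for a bivector field $\eta$, then $\Omega_z=c_z-\eta$ is a closed 2-form on $F(z)$. Call its integrals over 2-spheres the* periods *of $(c,\eta)$. If they all vanish, there is a 2-cochain $b$ with $\delta b=c$ and $\lambda b=\eta$.*

*(c) A pair $(\delta b,\lambda b+dv)$ has zero periods.*

*Proof.* (a) By (3.1), $db_z=\lambda b$ and $db_{z_0z_1}=b_{z_0}-b_{z_1}$. Let $\kappa(z,\cdot)$ be the primitive of the closed form $v-b_z$ that vanishes at $z$. Then $\lambda\kappa=v$. The function $(\delta\kappa-b)(z_0,z_1,\cdot)$ has zero differential and vanishes at $z_1$, so it is zero. Conversely, (3.1) forces $d\kappa(z,\cdot)=v-b_z$, which gives uniqueness.

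(b) By (3.1),
$$dc_z=\lambda c,\qquad dc_{z_0z_1}=c_{z_0}-c_{z_1},\qquad dc_{z_0z_1z_2}=c_{z_1z_2}-c_{z_0z_2}+c_{z_0z_1}.$$
So $\Omega_z$ is closed. If its periods vanish, Lemma 3.1(b), applied to $G_1\to M$, gives a smooth right-equivariant family of primitives $\alpha_z$. After subtracting the fiberwise differential of a function, we may assume that $\alpha_z$ vanishes at $z$.

The form $c_{z_0z_1}+\alpha_{z_1}-\alpha_{z_0}$ is closed. Let $b(z_0,z_1,\cdot)$ be its primitive vanishing at $z_1$. Then $b$ is smooth and normalized. The function $(\delta b-c)(z_0,z_1,z_2,\cdot)$ has zero differential and vanishes at $z_2$, so $\delta b=c$.

Evaluating $db(z_0,z_1,\cdot)$ at $z_1$ gives $b_{z_0}=-\alpha_{z_0}$. Hence (3.1) yields $\lambda b=c_z+db_z=c_z-\Omega_z=\eta$.

(c) Here $\Omega_z=-d(b_z+v)$, by (3.1). ∎

## 4. Operators on the groupoid

Identify a neighborhood of the units with a neighborhood of the zero section of $T^*M$. Use a positive density on $M$ to identify half-densities with functions.

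In the local case we use the standard quantization of $T^*M$, with $H=(0,1]$.

In the global case, apply Lemma 3.1(c) to $s:G\to M$ and $\omega/2\pi\hbar-\rho/2$, where $\rho$ is a first Chern form. This form is exact along $M$, since $M$ is Lagrangian and $TG|_M\cong TM\otimes\mathbb C$. So (Q) is equivalent to (2.2), and $G$ has a quantization. Near $M$ it differs from the standard one by a flat line bundle, which extends to $G$ by pull-back along $s$. After twisting, we may assume that it is standard near $M$.

### 4.1 The spaces $\mathcal O(n)$

The graph of the $n$-fold product is a Lagrangian submanifold $\Lambda_n\cong G_n$ of $G\times\overline G{}^{\,n}$, with $\Lambda_0=M$.

Near a unit, the momenta $p_j$ of the factors and the base point $x$ of the product are coordinates on $\Lambda_n$. Indeed, $\dim\Lambda_n=(n+1)m$, and a tangent vector at a unit with all $dp_j=0$ is tangent to the units. Hence $\Lambda_n$ has a generating function
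$$S_n(p,x)=\sum_jp_j\cdot x+R_n(p,x),\qquad R_n=O(|p|^2).$$
Consider the operators
$$K(u_1,\dots,u_n)(x)=\frac1{(2\pi\hbar)^{nm}}\int e^{\frac i\hbar(S_n(p,x)-\sum p_jy_j)}a(p,x,\hbar)\prod_ju_j(y_j)\,dp\,dy\tag{4.1}$$
with $a\sim\sum_{k\ge0}\hbar^ka_k$. They form a Lagrangian module near the units. It does not depend on the chart, since its scalar normalization is fixed by $K(1,\dots,1)=a(0,x,\hbar)$. By (A1) and §3.2 it extends uniquely along $\Lambda_n$. Let $\mathcal O(n)$ be its space of sections.

Thus $\mathcal O(0)=C^\infty(M)[[\nu]]$, and $\mathcal O(1)$ is the algebra of pseudodifferential operators on $G_1$. By stationary phase, the action of $K\in\mathcal O(n)$ on $\mathcal O(0)$ is the polydifferential series
$$\hat K(f_1,\dots,f_n)(x)=\big[a\,e^{R_n/\nu}\big](\nu\partial_{y_1},\dots,\nu\partial_{y_n},x)\prod_jf_j(y_j)\Big|_{y_j=x},\tag{4.2}$$
where $a$ and $R_n$ are expanded in Taylor series at $p=0$.

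Each projection $(g_1,\dots,g_n)\mapsto g_j$ is a submersion. So inserting $\Lambda_l$ in the $j$-th slot of $\Lambda_n$ is a transversal composition, and it gives the graph of the $(n+l-1)$-fold product. A string in $G_{n+l-1}$ comes from a unique pair of strings, and these lie in $G_n$ and $G_l$. By (A2) we obtain compositions
$$\circ_j:\mathcal O(n)\times\mathcal O(l)\to\mathcal O(n+l-1).$$
The target is the right module near the units by (4.2), and hence everywhere by uniqueness of the extension. The map $K\mapsto\hat K$ respects these compositions.

Call $\mu\in\mathcal O(2)$ a *product* if it is elliptic and $\mu(1,\cdot)=\mu(\cdot,1)=\mathrm{id}$. A **quantum multiplication** is a product whose associator
$$\operatorname{As}(\mu)=\mu\circ_2\mu-\mu\circ_1\mu\in\mathcal O(3)$$
vanishes.

In the global case, composable pairs form a closed subset of $G\times G$, so a quantum multiplication makes $\mathcal Q(G)$ an associative algebra. In the local case, choose a neighborhood $W$ of the units with $W^3\subset\bigcup_xB_x$. Associativity then holds for all $u,v,w$ with compact microsupport in $W$.

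### 4.2 Products and normalized operators

**Lemma 4.1.** *Products exist. Every product satisfies $\hat\mu(f,g)=fg+\nu\beta(df,dg)+O(\nu^2)$, where $\beta$ is a tensor with $\beta(df,dg)-\beta(dg,df)=\{f,g\}$.*

*Proof.* By (A1) and §3.2, the symbol bundle of $\mathcal O(2)$ is isomorphic to the pull-back of its restriction to $M$. That restriction is trivialized by $K\mapsto K(1,1)\bmod\hbar$. So there is an elliptic $\mu'\in\mathcal O(2)$.

We make it unital by Kaplansky's trick. The operators $A=\mu'(\cdot,1)$ and $B=\mu'(1,\cdot)$ are elliptic, hence invertible, and $A1=B1$. Then $\mu(u,v)=A^{-1}\mu'(u,B^{-1}Av)$ is a product.

Inserting $1$ in the $j$-th slot of (4.1) sets $p_j=0$. So for any product, $a=1$ and $R_2=0$ whenever $p_1=0$ or $p_2=0$. Thus $R_2=\beta^{jk}p_{1j}p_{2k}+O(|p|^3)$, and (4.2) gives the expansion. The target map is
$$t^j(x,p)=\partial_{p_{1j}}S_2(0,p,x)=x^j+\beta^{jk}p_k+O(|p|^2).$$
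Since $t$ is Poisson, $\{x^j,x^k\}=\beta^{jk}-\beta^{kj}$. ∎

Call $K\in\mathcal O(n)$ *normalized* if $K\circ_j1=0$ for all $j$. Given a product $\mu$, we regard symbols in degrees $1,2,3$ as functions, by dividing by the symbols of $\mathrm{id}$, $\mu$ and $\mu\circ_1\mu$ respectively. Let $\operatorname{Alt}$ denote the signed sum over permutations of the arguments.

**Lemma 4.2.** *Let $1\le n\le3$. If $K\in\mathcal O(n)$ is normalized, then its symbol $c$ is a normalized cochain, and*
$$\hat K=O(\nu^n),\qquad\operatorname{Alt}\hat K=\nu^n\lambda c+O(\nu^{n+1}).$$
*For $n=1,2$, every normalized cochain is the symbol of a normalized operator.*

*Proof.* The symbol is normalized by (A2). In (4.1), every $a_k$ vanishes whenever some $p_j=0$. So $c=\gamma(p_1,\dots,p_n)+O(|p|^{n+1})$ with $\gamma$ multilinear. The same formula holds for $a_0$, because the reference operators have amplitude $1$ at $p=0$. By (4.2),
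$$\hat K(f_1,\dots,f_n)=\nu^n\gamma(df_1,\dots,df_n)+O(\nu^{n+1}).$$

To compute $\lambda c$, put $z_0=1_x$ and move $z_j$ from $1_x$ for time $\tau_j$ along $\xi_{f_j}$. To first order, $z_j$ has momentum $-\tau_jdf_j$. Momenta add to first order under multiplication, so $g_j$ has momentum $\tau_jdf_j-\tau_{j-1}df_{j-1}$, with $\tau_0=0$. The coefficient of $\tau_1\cdots\tau_n$ in $c$ is therefore $\gamma(df_1,\dots,df_n)$. Hence $\lambda c=\operatorname{Alt}\gamma$.

For the last statement, take any $K$ with the given symbol. If $n=1$, replace it by $K-\mu(K1,\cdot)$. If $n=2$, put $K'=K-\mu(K(\cdot,1),\cdot)$ and take $K'-\mu(\cdot,K'(1,\cdot))$. These operators are normalized, and the corrections are $O(\hbar)$. ∎

## 5. Lifting a star product

Fix a star product $\star$. For $0\le k\le\infty$, a **$k$-lift** of $\star$ is a pair $(\mu,T)$ of a product and an equivalence such that
$$\operatorname{As}(\mu)\in\nu^k\mathcal O(3),\qquad\hat\mu-\star_T=O(\nu^{k+2}).$$
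An $\infty$-lift is thus a quantum multiplication with $\hat\mu=\star_T$.

We use the Hochschild–Kostant–Rosenberg theorem (HKR) in the following form. If $E$ is a bidifferential Hochschild 2-cocycle of $C^\infty(M)$ vanishing on constants, then $\operatorname{Alt}E$ is a bivector field. If $\operatorname{Alt}E=0$, then $E$ is the coboundary of a differential operator vanishing on constants.

By Lemma 4.1 and HKR, $0$-lifts exist.

### 5.1 The obstruction

Let $(\mu,T)$ be a $k$-lift with $k<\infty$. Its associator is normalized, because $\mu$ is unital. Define a 3-cochain $c$ by
$$c=\sigma(\nu^{-k}\operatorname{As}\mu)\quad(k\ge1),\qquad\quad\sigma(\mu\circ_2\mu)=e^c\,\sigma(\mu\circ_1\mu)\quad(k=0).$$
Logarithms are always chosen to vanish on the units. They exist by §3.2. They are normalized because each locus $z_{j-1}=z_j$ is connected and contains the units.

Write $\hat\mu-\star_T=\nu^{k+2}E$ with $E=E_0+O(\nu)$, and put $\eta=\operatorname{Alt}E_0$. We call $(c,\eta)$ the *obstruction* of the $k$-lift.

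**Lemma 5.1.** *$E_0$ is a Hochschild cocycle, so $\eta$ is a bivector field. Moreover $\delta c=0$ and $\lambda c=d\eta$.*

*Proof.* Any bilinear product satisfies
$$u\operatorname{As}(v,w,y)-\operatorname{As}(uv,w,y)+\operatorname{As}(u,vw,y)-\operatorname{As}(u,v,wy)+\operatorname{As}(u,v,w)\,y=0.$$
For $k\ge1$, taking symbols gives $\delta c=0$. For $k=0$, comparing the symbols of the five bracketings of four factors gives $e^{\delta c}=1$. Hence $\delta c=0$ by connectedness.

Let $\partial$ be the Hochschild differential of the associative product $\star_T$. Then
$$\operatorname{As}(\hat\mu)=\nu^{k+2}\,\partial E+O(\nu^{2k+4}).\tag{5.1}$$
By Lemma 4.2, the left side is $O(\nu^{k+3})$, and its antisymmetrization is $\nu^{k+3}\lambda c+O(\nu^{k+4})$. For $k=0$ this uses $\lambda(e^c-1)=\lambda c$, which holds because $c$ is normalized.

The coefficient of $\nu^{k+2}$ in (5.1) shows that $E_0$ is a Hochschild cocycle. Also, with commutators taken for $\star_T$,
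$$\operatorname{Alt}(\partial E)(f,g,h)=\sum_{\rm cyclic}\Big([f,\operatorname{Alt}E(g,h)]-\operatorname{Alt}E([f,g],h)\Big)=\nu\,d\eta(f,g,h)+O(\nu^2).$$
Antisymmetrizing the coefficient of $\nu^{k+3}$ in (5.1) now gives $\lambda c=d\eta$. ∎

### 5.2 Changing the lift

Call two $k$-lifts $(\mu,T)$ and $(\mu',T')$ *$k$-close* if
$$\mu'-\mu\in\nu^k\mathcal O(2),\qquad T'T^{-1}=1+\nu^{k+1}v+O(\nu^{k+2})$$
for some differential operator $v$. Any two $0$-lifts are $0$-close. For $k=\infty$, closeness means equality.

For finite $k$, the *difference* of the two lifts is the pair $(b,v)$. Here $b=\sigma(\nu^{-k}(\mu'-\mu))$ if $k\ge1$, and $\sigma(\mu')=e^b\sigma(\mu)$ if $k=0$.

**Lemma 5.2.** *The operator $v$ is a vector field, and the two obstructions satisfy*
$$c'-c=\delta b,\qquad\eta'-\eta=\lambda b+dv.$$

*Proof.* The operator $\mu'-\mu$ is normalized, so $\hat\mu'-\hat\mu=O(\nu^{k+2})$. Hence $\star_{T'}-\star_T=O(\nu^{k+2})$, which says that $v$ is a derivation.

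Taking symbols of the associators gives
$$c'-c=b(g_2,g_3)+b(g_1,g_2g_3)-b(g_1,g_2)-b(g_1g_2,g_3)=\delta b.$$
The coefficient of $\nu^{k+2}$ in $\operatorname{Alt}(\hat\mu'-\hat\mu)$ is $\lambda b$, by Lemma 4.2. In $\operatorname{Alt}(\star_{T'}-\star_T)$ it is
$$v\{f,g\}-\{vf,g\}-\{f,vg\}=-dv(f,g).$$
Subtracting gives the second formula. ∎

**Proposition 5.3.** *If the obstruction of a $k$-lift $(\mu,T)$ has zero periods, there is a $(k+1)$-lift $(\mu',T')$ with $\mu'\equiv\mu$ modulo $\nu^k$ and $T'\equiv T$ modulo $\nu^{k+2}$.*

*Proof.* By Lemmas 5.1 and 3.2(b), there is $b$ with $\delta b=-c$ and $\lambda b=-\eta$. Put $\mu'=\mu+\nu^kK$, where $K$ is normalized with symbol $b$ if $k\ge1$, and with symbol $e^b-1$ if $k=0$.

By Lemmas 4.2 and 5.2, $(\mu',T)$ is a $k$-lift with zero obstruction. Thus $\operatorname{As}(\mu')\in\nu^{k+1}\mathcal O(3)$, and the coefficient of $\nu^{k+2}$ in $\hat\mu'-\star_T$ is a symmetric Hochschild cocycle. By HKR, a change of $T$ at order $\nu^{k+2}$ removes it. ∎

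A *gauge transformation* is an elliptic $P\in\mathcal O(1)$ with $P1=1$. It acts on $k$-lifts by
$$(\mu,T)\mapsto\big(P\mu(P^{-1}\cdot,P^{-1}\cdot),\ \hat PT\big).$$

**Proposition 5.4.** *Let $0\le k\le\infty$. Any two $k$-lifts of $\star$ become $k$-close after a gauge transformation of the second.*

*Proof.* Suppose they are $j$-close for some $j<k$, with difference $(b,v)$. As $j$-lifts, both have zero obstruction. So $\delta b=0$ and $\lambda b=-dv$, by Lemma 5.2. Lemma 3.2(a) gives $\kappa$ with $\delta\kappa=b$ and $\lambda\kappa=-v$.

Take $P=1+\nu^jK$, where $K$ is normalized with symbol $\kappa$ if $j\ge1$, and with symbol $e^\kappa-1$ if $j=0$. By Lemma 4.2, $\hat P=1+\nu^{j+1}\lambda\kappa+O(\nu^{j+2})$. Applying $P$ to the second lift changes the difference to
$$(b-\delta\kappa,\ v+\lambda\kappa)=(0,0).$$
The lifts are now $(j+1)$-close. Continue by induction. If $k=\infty$, the composite of the gauge transformations converges $\nu$-adically. ∎

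**Proof of Theorem A, and of Theorem B for 2-connected fibers.** In these cases $\pi_2(F(z))=0$, so all periods vanish. Start with a $0$-lift and apply Proposition 5.3 repeatedly. The sequence converges $\nu$-adically, on the fixed domain $G_\bullet$, to an $\infty$-lift. ∎

**Proof of Theorem C.** If $\hat\mu'=\hat\mu_T$, then $(\mu',T)$ and $(\mu,1)$ are $\infty$-lifts of $\hat\mu$. Proposition 5.4 gives the required $P$.

For uniqueness, suppose that $P$ preserves $\mu$ and $\hat P=1$. If $P\equiv1$ modulo $\nu^j$, let $\kappa$ be the symbol of $\nu^{-j}(P-1)$, or $\log\sigma(P)$ when $j=0$. The computation in Proposition 5.4 gives $\delta\kappa=0$ and $\lambda\kappa=0$. So $\kappa=0$ by Lemma 3.2(a), and $P=1$ by induction. ∎

## 6. Vanishing of the periods

Let $\star_{\rm K}$ be the star product associated with the Poisson structure $\nu\pi$ by Kontsevich's formality morphism, globalized as in [Do] and [BDW, §2]. We use three properties of its equivalence class.

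**(K1)** It is compatible with pull-back by Poisson local diffeomorphisms.

**(K2)** If a ball $D$ has the zero Poisson structure, then $\star_{\rm K}$ on $N\times D$ is $\star_{\rm K}$ on $N$, with the point of $D$ as a parameter.

**(K3)** On a symplectic manifold, its characteristic class is $[\omega]/\nu$, with no higher terms.

Property (K1) holds because the construction is local once a torsion-free connection is chosen, and the class does not depend on that choice [BDW, §2]. For (K2), use a product connection that is flat on $D$. Kontsevich's formulas do not depend on the dimension, and their higher components vanish on constant vector fields, so the construction involves only the $N$-variables. Property (K3) is the comparison of the Kontsevich and Fedosov classes in [BDW, §4]. Fedosov's class agrees with Deligne's [Ne], and it determines a symplectic star product up to equivalence [GR].

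### 6.1 The model

**Lemma 6.1.** *Given an atlas on a symplectic manifold $N$, glue the local algebras of pseudodifferential operators by conjugation with the $U_{\alpha\beta}$. The resulting star product is equivalent to $\star_{\rm K}$.*

*Proof.* We use the description of Deligne's class in [GR, Ne]. Its $\nu^0$ term vanishes if the coefficient of $\nu^2$ in the star product is symmetric. Its $\nu$-derivative is $\nu^{-2}[\check\delta d_{\alpha\beta}]$, where $\check\delta$ is the Čech differential and the $\nu^{-1}\operatorname{ad}d_{\alpha\beta}$ are the differences of local $\nu$-Euler derivations. These are derivations of the form $\nu\partial_\nu+\xi+O(\nu)$, with $\xi$ a Liouville vector field.

By (A3), the gluing maps on Weyl symbols are $1+O(\nu^2)$. A partition of unity therefore gives a global symbol that agrees with each local Weyl symbol modulo $\nu^2$. The coefficient of $\nu^2$ in the product then differs from Moyal's by a Hochschild coboundary, so it is symmetric. Hence the $\nu^0$ term of the class vanishes.

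In each chart, the commutator with $\hbar\partial_\hbar$ acts on Weyl symbols as $\hbar\partial_\hbar+p\cdot\partial_p$. This is a $\nu$-Euler derivation. On overlaps, these derivations differ by $\nu^{-1}\operatorname{ad}d_{\alpha\beta}$, where
$$d_{\alpha\beta}=\nu\,(\hbar\partial_\hbar U_{\alpha\beta})U_{\alpha\beta}^{-1}$$
is a pseudodifferential operator of order zero. Here amplitudes are differentiated termwise. Differentiating (2.1) gives
$$\check\delta d=\nu\,\hbar\partial_\hbar\log w=-\ell,$$
which does not depend on $\nu$. So the class has no positive powers of $\nu$ either. Now apply (K3). ∎

**Proposition 6.2.** *Let $N$ be a connected, simply connected symplectic manifold, and $D$ a ball with the zero Poisson structure. Suppose that the groupoid*
$$G'=N\times\overline N\times T^*D\rightrightarrows N\times D$$
*is quantized as in §4. Then $\star_{\rm K}$ has an $\infty$-lift on $G'$.*

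*Proof.* Condition (2.2) for $G'$ restricts to (2.2) for $N$, so $N$ has a quantization. Since $G'$ is simply connected, its quantization is isomorphic to the product quantization.

Sections of the product quantization are locally kernels $k(x,x',y)$ of operators on $N$, depending on $y\in D$. Put
$$\mu_0(k_1,k_2)(x,x'',y)=\int k_1(x,x',y)\,k_2(x',x'',y)\,dx'.$$
This formula is invariant under changes of chart. It defines an associative elliptic Fourier integral operator along $\Lambda_2$. Its unit $e$ is the identity kernel, an elliptic Lagrangian section along $N\times D$.

Multiply $\mu_0$ by a scalar, and $e$ by the inverse scalar, so that $\mu_0\in\mathcal O(2)$ is elliptic. Since $\mu_0(e,\cdot)=\mathrm{id}$, the section $e$ is then elliptic in $\mathcal O(0)$. Choose an elliptic $P\in\mathcal O(1)$ with $P1=e$, for instance $P=\mu(e,\cdot)$ for any product $\mu$. Then $\mu_1=P^{-1}\mu_0(P\cdot,P\cdot)$ is a quantum multiplication.

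The algebra $(\mathcal O(0),\mu_0)$ is the algebra of smooth $D$-families of pseudodifferential operators on $N$. By (A1), its isomorphism with $(C^\infty(N\times D)[[\nu]],\hat\mu_1)$ is a series of differential operators whose leading term is multiplication by a function. It preserves units, so it is an equivalence. Lemma 6.1 and (K2) now show that $\hat\mu_1$ is equivalent to $\star_{\rm K}$. ∎

### 6.2 Spheres over regular leaves

Let $G$ be as in Theorem B. A point of $M$ is *regular* if the rank of the Poisson structure is constant near it. The regular points form a dense open union of leaves.

**Lemma 6.3.** *Let $x$ be regular and $0\ne[\Sigma]\in\pi_2(s^{-1}(x))$. There are $N$ and $D$ as in Proposition 6.2, and a groupoid morphism $\Phi:G'\to G$, such that:*

- *$\Phi$ is a local symplectomorphism covering a Poisson local diffeomorphism $\varphi:N\times D\to M$;*
- *$[\Sigma]$ is the image of a sphere in a source fiber of $G'$.*

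*Proof.* Let $L$ be the leaf through $x$. The map $t:s^{-1}(x)\to L$ is a principal bundle for a Lie group. Lie groups have trivial $\pi_2$, so $t_*$ is injective on $\pi_2$.

If $\dim L=2$, then $L$ is a sphere, and we take $N=L$. If $\dim L\ge4$, represent $t_*[\Sigma]$ by an immersed sphere through $x$, and let $N$ be a small disc bundle in its normal bundle. In both cases $N$ deformation retracts onto a 2-sphere and has a local diffeomorphism to $L$. This map sends a point $n_0$ to $x$, and a sphere $\Sigma'$ based at $n_0$ to a representative of $t_*[\Sigma]$. By homotopy lifting, we may assume that $\Sigma$ is based at $1_x$ and that $t\circ\Sigma$ is the image of $\Sigma'$.

Since $N$ is simply connected, there is no holonomy along it. After shrinking $N$, transport of a small transversal ball $D$ extends $N\to L$ to a local diffeomorphism $\varphi:N\times D\to M$ that maps each slice $N\times\{y\}$ into a leaf. Let $\omega_y$ be the induced symplectic form on that slice.

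We claim that $[\omega_y]$ is constant for small $y$. Extend $\Sigma$ to a smooth family of spheres $\Sigma_y$ in $s^{-1}(\varphi(n_0,y))$, based at the units. For small $y$, the sphere $t\circ\Sigma_y$ lifts through $\varphi$ to a sphere in $N\times\{y\}$ close to $\Sigma'$. On a source fiber, $\omega$ is the pull-back by $t$ of the symplectic form of the leaf. Therefore
$$\int_{\Sigma'}\omega_y=\int_{\Sigma_y}\omega .$$
The right side is constant because $\omega$ is closed. As $\Sigma'$ spans $H_2(N;\mathbb R)$, the claim follows.

By Lemma 3.1(b), $\omega_y-\omega_0$ has a smooth family of primitives, which we may take to vanish at $y=0$. Apply Moser's argument with parameters near the compact sphere. After shrinking $N$ and $D$ and changing $\varphi$, we get $\omega_y=\omega_0$ for all $y$. So $\varphi$ is a Poisson map from the product $N\times D$.

The source fibers of $G'$ are simply connected, so the induced map of cotangent Lie algebroids integrates to a morphism $\Phi:G'\to G$. It is a local diffeomorphism. It is symplectic because multiplicative forms on a source-connected groupoid are determined by their infinitesimal data.

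Finally, $\Phi$ maps the sphere $\Sigma'$ in the source fiber over $(n_0,0)$ to a class with the same $t_*$-image as $[\Sigma]$. By injectivity of $t_*$, this class is $[\Sigma]$. ∎

### 6.3 Proof of Theorem B

By Proposition 5.3 and passage to the limit, it suffices to show that the obstruction $(c,\eta)$ of every $k$-lift $(\mu,T)$ of $\star_{\rm K}$ has zero periods.

First let $\Sigma$ be a homotopically nontrivial sphere in the source fiber over a regular point. Take $\Phi:G'\to G$ from Lemma 6.3, and pull back the quantization of $G$ to $G'$. Compositions are defined on germs, so $(\mu,T)$ pulls back to a $k$-lift of $\varphi^*\star_{\rm K}$, with obstruction $\Phi^*(c,\eta)$.

By (K1) and Proposition 6.2, $\varphi^*\star_{\rm K}$ also has an $\infty$-lift. By Proposition 5.4, we may take this lift to be $k$-close to the pulled-back one. Its obstruction is zero, so Lemma 5.2 gives
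$$\Phi^*(c,\eta)=(\delta b,\lambda b+dv)$$
for some $b$ and $v$. By Lemma 3.2(c), this pair has zero periods. Since $[\Sigma]$ comes from a source fiber of $G'$, the period of $(c,\eta)$ over $\Sigma$ vanishes.

Now let $\Sigma$ be a sphere in an arbitrary source fiber $s^{-1}(x)$. It extends to a smooth family of spheres $\Sigma_{x'}$ in the nearby source fibers. The period over $\Sigma_{x'}$ is continuous in $x'$ and vanishes on the dense set of regular points. Hence it vanishes at $x$. ∎

## 7. Two complements

### Inversion

Call a star product *Hermitian* if $\overline{f\star g}=\bar g\star\bar f$, with $\hbar$ real.

**Corollary 7.1.** *Let $\mu$ be a local or global quantum multiplication whose expansion is equivalent to a Hermitian star product. Then inversion is quantized by an antilinear elliptic Fourier integral operator $J$ with $J^2=1$ and $J\mu(u,v)=\mu(Jv,Ju)$.*

*Proof.* Let $*$ be the induced antilinear anti-involution of $\hat\mu$. Inversion is antisymplectic, fixes the units, and has graph diffeomorphic to $G_1$. As in §4.1 and Lemma 4.1, it is quantized by an elliptic antilinear operator $J_0$ with $J_01=1$. Its expansion $\hat J_0$ is complex conjugation followed by an equivalence.

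The operator $\mu'(u,v)=J_0^{-1}\mu(J_0v,J_0u)$ is a quantum multiplication, and $\hat J_0^{-1}\circ *$ is an equivalence from $\hat\mu$ to $\hat\mu'$. By Theorem C it lifts to an isomorphism $P$. Then $J=J_0P$ is an anti-automorphism of $\mu$ with $\hat J=*$. The automorphism $J^2$ has trivial expansion, so $J^2=1$ by the uniqueness in Theorem C. ∎

### Not every star product extends globally

Let $M=S^2$ and $G=S^2\times\overline{S^2}$. Every 2-cocycle $b$ of this pair groupoid is the coboundary of $\kappa(x,y)=b(x_0,x,y)$.

If two quantum multiplications agree modulo $\nu^j$, their leading difference $b$, defined as in §5.2, is such a cocycle. A gauge transformation therefore removes it. By induction, all quantum multiplications on $G$ are isomorphic.

Star products on $S^2$ are classified by an affine space over $\mathbb C[[\nu]]$. By Theorem A, all of them lift near the units. By Theorem B and the uniqueness just proved, Kontsevich's class is the only one that lifts to $\mathcal Q(G)$.
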